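\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\theenumi}{\roman{enumi}}

\newcommand\sO{\mathcal{O}}
\newcommand\sE{\mathcal{E}}
\newcommand\sF{\mathcal{F}}
\newcommand\sG{\mathcal{G}}
\newcommand\sH{\mathcal{H}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fj{\mathfrak{j}}
\newcommand\Aff{\mathbb{A}}
\newcommand\PP{\mathbb{P}}
\newcommand\id{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Hom}{Hom}
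\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\GL}{GL}

\begin{document}

\title{Functorial Macaulayfication of algebraic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Cohen--Macaulay birational models of varieties over a perfect field that commute with all smooth surjective morphisms. The method also shows that de Jong's theorem holds equivariantly for connected solvable groups if and only if functorial resolution of singularities exists.
\end{abstract}

\maketitle

\section*{Introduction}

Fix a perfect field $k$ of characteristic $p>0$. By a \emph{variety} we mean a reduced scheme $X$ of finite type over $k$, and we write $X^\circ$ for its smooth locus. Our main result is that varieties can be made Cohen--Macaulay functorially.

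\begin{theoremalpha}\label{T:main}
One can attach to every variety $X$ a projective birational morphism $\widetilde X\to X$ such that
\begin{enumerate}
\item $\widetilde X$ is a Cohen--Macaulay variety and $\widetilde X\to X$ is an isomorphism over $X^\circ$; and
\item $\widetilde Y=\widetilde X\times_XY$ for every smooth surjective morphism $Y\to X$.
\end{enumerate}
\end{theoremalpha}

Macaulayfication was introduced by Faltings~\cite{Fal78} as a weak form of resolution of singularities. Its existence is due to Kawasaki~\cite{Kaw00}, and H{\o}nsen gave another construction~\cite[\S4.1]{Hon04}. \v{C}esnavi\v{c}ius showed that the Cohen--Macaulay locus can be preserved~\cite{Ces21} and MacBrough obtained normal models~\cite{Mac26}. These results do not provide compatibility with smooth morphisms. In characteristic zero, Theorem~\ref{T:main} follows from functorial resolution~\cite{Wlo05}. A functorial resolution in characteristic $p$ has been announced in~\cite{Tia26}; we have not verified that work and do not use it.

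Functoriality is what allows models to be glued and symmetries to be lifted.

\begin{corollaryalpha}\label{C:stacks}
Every automorphism of a variety $X$, and every action of a smooth algebraic group on $X$, lifts to $\widetilde X$. Every reduced algebraic stack of finite type over $k$ admits a proper, birational and representable morphism from a Cohen--Macaulay stack.
\end{corollaryalpha}
\begin{proof}
For the first assertion, apply (ii) to the automorphism, or to the action and the projection $G\times X\to X$. For the second, let $U\to\mathcal X$ be a smooth cover by a variety. If $T$ is affine and \'etale over $U\times_{\mathcal X}U$, then both maps $T\amalg U\to U$ are smooth and surjective. The two pull-backs of $\widetilde U$ thus agree. The cocycle condition holds on a dense open subset, so $\widetilde U$ descends.
\end{proof}

We prove a little more than (ii). Among the varieties whose singularities occur, up to smooth morphisms, on one given variety, the models can be chosen to commute with \emph{all} smooth morphisms (Lemma~\ref{L:descent}). We do not prove that a single choice commutes with all open immersions of all varieties, and we do not claim that $\widetilde X\to X$ preserves the Cohen--Macaulay locus.

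Theorem~\ref{T:main} rests on the following structure theorem. It replaces the infinite-dimensional collection of all local symmetries of $X$ by one linear algebraic group.

\begin{theoremalpha}\label{T:structure}
Let $X$ be a variety. There exist a projective birational morphism $X'\to X$ that is an isomorphism over $X^\circ$, a product $G$ of general linear groups, a projective $G$-variety $Z$ containing $G$ as a dense orbit, and a smooth morphism
\[
X'\to[Z/G]
\]
with the following property. For every pair of smooth morphisms $T\rightrightarrows X$, the two pull-backs of $X'$ to $T$ coincide, and so do the two induced maps to $[Z/G]$.
\end{theoremalpha}

The closest result that we know is in differential geometry: a singular foliation comes from a Lie algebroid after a Nash-type blow-up~\cite{Moh21,Lou23}. Here vector fields do not suffice, since orbit maps can be inseparable and discrete symmetries have to be included.

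\subsection*{Outline of the proof}
In Section~\ref{S:presentations} we consider flat maps $X'\to[Z/G]$ that are invariant under all local symmetries. We call such a map \emph{tight} where it is smooth and the orbits are open in its fibers. Unlike smoothness, tightness survives refinement. By the quasi-compactness of the Riemann--Zariski space, it is then enough to achieve tightness at one valuation at a time.

This is done by induction on the rank. Section~\ref{S:families} provides two finite-dimensional families of symmetries, a connected one and one that realizes all jets of a given order. In Section~\ref{S:orbits} we show that together they sweep out the whole orbit of a valuation. The orbit therefore has only finitely many ``generic points''. In Section~\ref{S:tight} we construct an invariant vector bundle that detects one of them, and obtain Theorem~\ref{T:structure}.

It remains to make $Z$ Cohen--Macaulay equivariantly. In Section~\ref{S:solvable} we pass to a Borel subgroup and fiber $Z$ in curves.

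\subsection*{Further applications}
Theorem~\ref{T:structure} applies to any property that is local for the smooth topology. In Section~\ref{S:applications} we apply it to smoothness. We find that, over an algebraically closed field, equivariant alterations for connected solvable groups exist if and only if there is a resolution of singularities commuting with all smooth morphisms.

\section{Correspondences and presentations}\label{S:presentations}

In this section we set up the invariant objects on a variety $X$ and define tightness.

\subsection{Invariant lattices}
A \emph{correspondence} is a variety $T$ with two smooth morphisms $s,t\colon T\to X$. This is an algebraic version of the bisubmersions of~\cite{AS09}. Exchanging $s$ and $t$ gives $T^{-1}$, and the composite is $TT'=T\times_{t,X,s}T'$. We also use correspondences of $X_\kappa$ for field extensions $\kappa/k$. Such a correspondence spreads out over a smooth $k$-subalgebra of $\kappa$, so it maps flatly to a correspondence over $k$, compatibly with $s$ and $t$. Allowing it therefore changes none of the notions below.

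Let $X'\to X$ be a birational morphism of varieties that is an isomorphism over $X^\circ$, and let $j\colon X^\circ\to X'$ be the inclusion. A \emph{lattice} of rank $n$ on $X'$ is a coherent subsheaf $M\subseteq j_*\sO^n_{X^\circ}$ that equals $\sO^n$ on $X^\circ$. A lattice on $X$ is \emph{invariant} if $s^*M=t^*M$, as lattices on $T$, for every correspondence $T$. An example is the radical ideal $\fj$ of $X\smallsetminus X^\circ$.

A \emph{model} of $X$ is the blow-up $X'=\Proj\bigoplus_eJ^e$ of an invariant lattice $J$ of rank one. The two pull-backs of a model to $T$ coincide. Every correspondence of $X$ thus induces one of $X'$, and \emph{invariant} objects on $X'$ are defined using these induced correspondences. Two models are dominated by a third, the blow-up of the product of the lattices.

\begin{lemma}\label{L:lattices}
Let $\pi\colon X'\to X$ be the model given by $J$ and let $M$ be an invariant lattice of rank $n$ on $X'$.
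\begin{enumerate}
\item For $e\gg0$ we have $J^eM=N\sO_{X'}$ for an invariant lattice $N$ on $X$.
\item If $n=1$, then the blow-up of $X'$ in $M$ is a model of $X$.
\item There is a model $X''\to X'$ such that $M\sO_{X''}$ is locally free.
\end{enumerate}
\end{lemma}
\begin{proof}
In (i), take $N=\pi_*(J^eM)$, which is invariant by flat base change. The blow-up in (ii) is the blow-up of $JN$. For (iii), blow up the image of $\bigwedge^nM$ in $j_*\sO_{X^\circ}$. By Cramer's rule, $n$ sections whose determinant generates this image form a basis of $M\sO_{X''}$.
\end{proof}

We say that a variety $Y$ is \emph{covered} by $X$ if there are smooth morphisms $Y\leftarrow S\to X$ of varieties with $S\to Y$ surjective.

\begin{lemma}\label{L:descent}
An invariant lattice on $X$ induces an invariant lattice on every variety covered by $X$, compatibly with all smooth morphisms between such varieties. The same holds for models and for invariant lattices on models.
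\end{lemma}
\begin{proof}
The pull-back to $S$ descends to $Y$ because $S\times_YS$ is a correspondence of $X$. Let $Y'\to Y$ be smooth, with $Y'$ covered by $X$ via $S'$. The correspondence $S'\times_YS$ shows that the object on $Y'$ is the pull-back of the object on $Y$. For $Y'=Y$, this is independence of $S$.
\end{proof}

Normalization commutes with smooth morphisms, and every model of the normalization $X^\nu$ is a model of $X$: push the lattice forward. Moreover, $X^\nu$ has a smooth cover by an affine scheme of pure dimension, obtained by multiplying connected affine open subsets by affine spaces. In view of Lemma~\ref{L:descent}, we make the following assumption until the end of Section~\ref{S:tight}:
\[
\text{$X=\Spec A$ is normal and of pure dimension $d$.}
\]
The maps $s$ and $t$ of a correspondence then have the same relative dimension at every point.

\subsection{Presentations}
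Let $G$ be a smooth connected linear group. An \emph{embedding} of $G$ is a closed $G$-stable subvariety of the projective space of a representation, with a dense open orbit identified with $G$ under left translation. Embeddings of homogeneous spaces $G/H$ are defined in the same way. Normalizations of embeddings and their blow-ups in non-zero $G$-stable ideals are embeddings.

Let $X'$ be a model and let $\sE_1,\dots,\sE_l$ be locally free invariant lattices on $X'$ of ranks $n_1,\dots,n_l$. Put $G=\prod\GL_{n_i}$ and let $P=\prod\Isom(\sE_i,\sO^{n_i})$ be the $G$-torsor of frames over $X'$. Its restriction to $X^\circ$ is $X^\circ\times G$. Every correspondence $T$ lifts to a correspondence $T_P$ of $P$, given over $X^\circ$ by $s\times\id_G$ and $t\times\id_G$.

\begin{definition}
A \emph{presentation} consists of $X'$ and $\sE_1,\dots,\sE_l$ as above, and a normal embedding $Z$ of $G$ such that the projection $X^\circ\times G\to G$ extends to a flat morphism $q\colon P\to Z$. A second presentation \emph{refines} it if its model dominates $X'$, its list of lattices includes the pull-backs of the $\sE_i$, and the projection $G'\to G$ extends to $Z'\to Z$.
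\end{definition}

The fibers of $q$ have pure dimension $d$. We have $qs=qt$ on $T_P$, since this holds on a dense open subset. So $q$ defines an invariant flat map $X'\to[Z/G]$.

\begin{lemma}\label{L:flatten}
Let $X'$, $G$ and $P$ be as above and let $Z_0$ be an embedding of $G$.
\begin{enumerate}
\item The closure in $P\times Z_0$ of the graph of $X^\circ\times G\to G$ is $P\times_{X'}X''$ for a model $X''\to X'$.
\item There is a presentation whose model dominates $X'$, whose lattices are the pull-backs of the $\sE_i$, and whose embedding dominates $Z_0$.
\end{enumerate}
In particular, finitely many presentations have a common refinement.
\end{lemma}
\begin{proof}
(i) The homogeneous coordinates of $G\to Z_0$ span a $G$-stable space of functions on $G$ without common zeros. They generate a $G$-stable fractional ideal on $P$, whose blow-up is the closure of the graph. This ideal descends to a lattice on $X'$. The lattice is invariant because correspondences do not change the coordinate in $G$.

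(ii) Since $P$ is affine over the quasi-projective scheme $X'$, it has an equivariant immersion into the projective space $\PP$ of a representation. Let $X_1\subseteq\PP$ be the closure of $X^\circ\times\{1\}$. Let $Z$ be the normalization of the closure of $G$ in $Z_0\times\Hilb(\PP)$, where $g\mapsto(g,[gX_1])$. The universal family in $\PP\times Z$ is flat over $Z$, so it is the closure of its part over $G$. The closure of the graph in $P\times Z$ is open in this family, hence flat over $Z$. Now apply (i) to $Z$.
\end{proof}

\subsection{Tightness}
Fix a presentation. For a geometric point $y$ of $P$, let $F_y$ be the geometric fiber of $q$ through $y$. For a correspondence $T$, let $T_y$ be the fiber of $s\colon T_P\to P$ over $y$. Then $t$ maps $T_y$ into $F_y$.

\begin{definition}
The point $y$ is \emph{tight} if $q$ is smooth at $y$ and $\dim t(T_y)=d$ for some correspondence $T$.
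\end{definition}

If $T$ has relative dimension $r$, the second condition says that $(s,t)\colon T_P\to P\times P$ has fiber dimension at most $r-d$ at some point of $T_y$. It is therefore open in $y$. Tightness is also stable under $G$. It is invariant because $qs=qt$ and correspondences can be composed. The tight locus is thus the preimage of an invariant open subset of $X'$. This subset contains $X^\circ$, as the correspondence $X^\circ\times X^\circ$ shows.

\begin{lemma}\label{L:criterion}
Let $Y\to Z$ be flat and of finite type, with fibers of pure dimension $d$. Let $O\subseteq P$ be open and let $e\colon O\to Y$ be a $Z$-morphism that is an open immersion on a dense open subset. Suppose that for some correspondence $T$ and some $\tau\in T_y$ with $t(\tau)\in O$, the point $e(t(\tau))$ is a generic point of the geometric fiber $Y_{q(y)}$ at which this fiber is reduced. Then $y$ is tight.
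\end{lemma}
\begin{proof}
For dimension reasons $t(\tau)$ is a generic point of $F_y$. So $\dim t(T_y)=d$ and $e$ is quasi-finite at $t(\tau)$. At the image point, $Y$ is smooth over $Z$, hence normal. By Zariski's main theorem, $e$ is a local isomorphism at $t(\tau)$. Thus $q$ is smooth at $t(\tau)$, and then also at $y$.
\end{proof}

\begin{corollary}\label{C:refine}
In a refinement, every point above a tight point is tight.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{L:criterion} to $P'\to P\times_ZZ'$.
\end{proof}

\section{Families of symmetries}\label{S:families}

In this section $\kappa$ is an uncountable algebraically closed extension of $k$. We extend scalars to $\kappa$ without changing the notation.

\subsection{Connected families}
For an ind-\'etale $A$-algebra $R$, let $R[u]^h$ be the henselization of $R[u]$ along $u=0$. Let $\HS(R)$ be the set of $\kappa$-homomorphisms $\varphi\colon A\to R[u]^h$ that reduce to the structure map modulo $u$. These are the algebraic Hasse--Schmidt derivations. Each extends uniquely to a $\kappa[u]$-automorphism of $R[u]^h$ that is the identity modulo $u$, so $\HS(R)$ is a group. For $a\in R$, the substitution $u\mapsto au$ gives an element $\varphi(au)\in\HS(R)$.

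We recall a form of Eisenstein's theorem.

\begin{lemma}\label{L:eisenstein}
Let $R$ be a domain, let $0\neq f\in R$ and let $y\in uR_f[u]^h$. Then $y(f^Nu)\in R[u]^h$ for $N\gg0$.
\end{lemma}
\begin{proof}
By the Jacobian criterion, $y$ is one coordinate of a solution $\mathbf y\equiv0\pmod u$ of a square system $\mathbf y=Q(u,\mathbf y)$, where the entries of $Q$ lie in the ideal $(u)+(\mathbf y)^2$ of $R_f[u,\mathbf y]$. For $N\gg0$, the substitution $u=f^{2N}u'$, $\mathbf y=f^N\mathbf y'$ gives a system of the same form over $R$. Its unique solution that vanishes at $u'=0$ lies in $R[u']^h$.
\end{proof}

The next result says that local symmetries are approximated by global ones. It is close to Miyamoto's theorem that integrable derivations commute with localization~\cite{Miy25}. We give a direct proof of the form that we need.

\begin{proposition}\label{P:HS}
Let $R$ be a strict henselization of a local ring of $X$ and let $m\geq1$. Every $\varphi\in\HS(R)$ is congruent modulo $u^m$ to a finite product of elements $\psi(au)$ with $\psi\in\HS(A)$ and $a\in R$.
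\end{proposition}
\begin{proof}
We may assume that $A$ is a domain. Let $\sH_m$ be the sheaf on the small \'etale site of $X$ of those automorphisms of $\sO[u]/u^m$ that locally lift to $\HS$. The map $\sH_{m+1}\to\sH_m$ is surjective. Its kernel $\sF_m$ consists of automorphisms $\id+u^m\delta$, and we view it as a subsheaf of $\Der_\kappa(\sO)$. It is stable under multiplication by $m$th powers.

Write $m=p^em'$ with $p\nmid m'$. The coefficient of $\lambda^{p^e}$ in $(1+\lambda a)^m$ is $m'a^{p^e}$, and every element of $\kappa$ is an $m$th power. By interpolation in $\lambda$, every $p^e$th power is a sum of $m$th powers. Hence $\sF_m$ is a submodule of $\Der_\kappa(\sO)$ when we let $a\in\sO$ act by $a^{p^e}$. With this action $\Der_\kappa(\sO)$ is coherent.

Let $\sG_m\subseteq\sF_m$ be the coherent submodule generated by the classes of those $\psi\in\HS(A)$ that are the identity modulo $u^m$. By successive approximation, it is enough to prove that $\sG_m=\sF_m$ for all $m$.

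Suppose not, and choose a point $x$ of minimal codimension at which the stalks differ for some $m$. Restrict all sheaves to $\Spec\sO_{X,x}$. For every $i$, the quotient $\sF_i/\sG_i$ is a submodule of a coherent sheaf and is supported at the closed point. Its stalk has finite length, so it is coherent by Galois descent. Every $\sF_i$ is therefore coherent on $\Spec\sO_{X,x}$ and has vanishing $H^1$.

A section $\delta\in\sF_m(\sO_{X,x})$ thus lifts successively to all $\sH_i$. This gives a homomorphism $A\to\sO_{X,x}[[u]]$ congruent to $\id+u^m\delta$ modulo $u^{m+1}$. By Popescu's theorem, solutions of polynomial equations in the completion of an excellent ring along an ideal can be approximated in the henselization~\cite[Tag~0AH5]{Stacks}. So some element of $\HS(\sO_{X,x})$ satisfies the same congruence. It is defined over $A_f$ for some $f$ with $f(x)\neq0$. Lemma~\ref{L:eisenstein}, applied to the images of generators of $A$, gives an element of $\HS(A)$ congruent to $\id+u^mf^{Nm}\delta$. Thus $\delta\in\sG_m$, a contradiction.
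\end{proof}

\begin{proposition}\label{P:connected}
Fix a presentation. There is a correspondence $D$ over $\kappa$ such that
\begin{enumerate}
\item $s$ and $t$ have a common section, and $s$ has geometrically connected fibers; and
\item $\dim t(D_y)=d$ for every tight geometric point $y$.
\end{enumerate}
\end{proposition}
\begin{proof}
An element $\psi\in\HS(A)$ is a morphism $t\colon D_\psi\to X$ from an \'etale neighborhood $D_\psi$ of $X\times\{0\}$ in $X\times\Aff^1$, and $(t,u)$ is \'etale along the zero section. After shrinking, $D_\psi$ is a correspondence satisfying (i), by \cite[15.6.5]{EGA}. Call a finite composite of such correspondences a \emph{word}. Words satisfy (i), and $D$ and $D'$ both embed in $DD'$. The locus where $\dim t(D_y)=d$ is open and $P$ is noetherian. So it is enough to find a suitable word for one tight point $y\colon\Spec\Omega\to P$.

Choose a word $D$ for which the irreducible set $C=\overline{t(D_y)}$ has maximal dimension. Then $t(D'_y)\subseteq C$ for every word $D'$. We claim that $\dim C=d$.

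Let $R$ be the strict henselization of $X$ at the image of $y$. Choose a correspondence $T$ and a component of $T_y$ with $d$-dimensional image, and let $\sigma$ be a section of $s$ over $R$ through that component. Then $(\sigma,\sigma)$ is a common section over $R$ of the two maps of $S=TT^{-1}$. Let $S_y^0$ be the component of $S_y$ that it meets. We have $S_y=T_y\times_{t,F_y,t}T_F$, where $T_F$ is the restriction of $T_P$ to $F_y$. Since $F_y$ is smooth along the image of $T_y$, the projection $S^0_y\to T_F$ is generically flat. As $s\colon T_F\to F_y$ is smooth, the image of $S_y^0$ in $F_y$ has dimension $d$.

Choose \'etale coordinates $u_1,\dots,u_r$ for $s\colon S\to X$ that vanish on the section. For $\lambda\in\kappa^r$, the line $u_i=\lambda_iu$ defines an element $\varphi_\lambda\in\HS(R)$ and an arc $\Spec\Omega[[u]]\to F_y$. Modulo $u^m$ this arc only depends on $\varphi_\lambda$ modulo $u^m$. Indeed, it is obtained by evaluating at $y$ the unique extension of $\varphi_\lambda\times\id_G$ to a map $P\times_X\Spec R[u]/u^m\to P$.

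By Proposition~\ref{P:HS}, $\varphi_\lambda$ is given modulo $u^m$ by a section of a word. The arc thus lies in $C$ modulo every $u^m$, hence lies in $C$. A power series over $\Omega$ that vanishes on all these lines is zero. Therefore $S_y^0$ maps into $C$, and $\dim C=d$.
\end{proof}

\subsection{Jets}
Fix $x\in X(\kappa)$ and $n\geq2$, and put $x_n=\Spec\sO_{X,x}/\fm_x^n$. For a correspondence $T$, let $S_T$ be the scheme of sections $\sigma$ of $s$ over $x_n$ such that $t\sigma$ is injective on the tangent space of $X$ at $x$. It is smooth over $\kappa$, and $\sigma\mapsto t\sigma$ maps it to the finite type scheme $\Hom(x_n,X)$. The following argument combines Artin approximation with homogeneity, as in the work of Chiu and Hauser on isosingular loci~\cite{CH21}.

\begin{proposition}\label{P:jets}
Let $E\subseteq\Hom(x_n,X)(\kappa)$ be the union of the images of all $S_T(\kappa)$ and let $\overline E$ be its reduced closure. There is a correspondence $T^0$ such that every point of $E$ is the image of a point at which $S_{T^0}\to\overline E$ is flat.
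\end{proposition}
\begin{proof}
A point of $S_T(\kappa)$ extends to a section of $s$ over the henselization of $X$ at $x$. This section is transversal to the fiber of $t$, so $t\sigma$ is \'etale. Conversely, an \'etale germ is given by a correspondence of relative dimension zero. Hence $E$ is the set of jets of \'etale germs $(X,x)\to(X,x')$ with $x'$ arbitrary. By Artin approximation~\cite[Thm.~1.10]{Art69}, it is also the set of jets of isomorphisms of formal neighborhoods.

Since $\kappa$ is uncountable, countably many constructible conditions have a common solution as soon as every finite set of them has. Thus $E$ consists of the jets that, for every $m\geq n$, extend to an isomorphism of $x_m$ with some $x'_m$. It is therefore a countable intersection of constructible sets.

On the other hand, $X$ is defined over a countable perfect field, and by spreading out, the correspondences over this field already give all of $E$. So $E$ is the union of the images of countably many $S_T$. By the same compactness, finitely many suffice. It follows that some $S_T\to\overline E$ is flat at some closed point.

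Composition with an \'etale germ $(X,x')\to(X,x'')$ defines an \'etale germ on $\Hom(x_n,X)$. It preserves $E$, hence $\overline E$, and these germs act transitively on $E$. Composing $T$ with such a germ, we can move the flat point to lie over any given point of $E$. Images of flat loci are open in the noetherian scheme $\overline E$, so we can take for $T^0$ a finite disjoint union of these composites.
\end{proof}

\section{Orbits of valuations}\label{S:orbits}

In this section we show that the orbit of a valuation is swept out by a single correspondence, provided that its first coarsening is tight.

By a \emph{valuation} we mean a $k$-morphism $v\colon\Spec V\to X$ that takes the generic point into $X^\circ$. Here $V$ is a valuation ring of finite rank, its fraction field $K$ is algebraically closed, and its residue field $\kappa$ has uncountable transcendence degree over $k$. We choose a coefficient field $k\subseteq\kappa\subseteq V$. For a correspondence $T$ over $k$ or $\kappa$, let $T_v$ be the pull-back of $s$ along $v$. We put
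\[
T(v)=t(T_v(V))\subseteq X(V),\qquad \Gamma v=\bigcup_TT(v).
\]
The \emph{orbits} $\Gamma v$ are the classes of an equivalence relation. A presentation is \emph{tight at $v$} if the center of $v$ on $X'$ lies in the tight locus. This only depends on $\Gamma v$.

Suppose that $V$ has positive rank, and let $\fp$ be its largest non-maximal prime. We write $V^\flat=V_\fp$, with residue field $\kappa^\flat$, and $v^\flat$ for the induced valuation. Then $V/\fp$ is a valuation ring of rank one of $\kappa^\flat$.

Fix a presentation that is tight at $v^\flat$. Choose a lift $y\in P(V)$ of $v$ and put
\[
F=P\times_{Z,q(y)}\Spec V.
\]
This is flat and of finite presentation over $V$. Every correspondence gives a map $t\colon T_v\to F$, and in this way we regard $\Gamma v$ as a subset of $F(V)$. The fiber $F_{\kappa^\flat}$ is smooth along the images of these maps.

We use the following standard fact.
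\begin{itemize}
\item[$(*)$] Over a valuation ring with algebraically closed fraction field, every rational point of the closed fiber of a flat scheme of finite presentation extends to a section.
\end{itemize}
Indeed, flatness gives such a section over an extension of valuation rings, and algebraically closed valued fields are model complete.

\begin{lemma}\label{L:ball}
Let $D$ be as in Proposition~\ref{P:connected}. There are $w\in D(v)$ and $b\in\fm_V\smallsetminus\fp$ such that $D(v)$ contains every point of $F(V)$ that is congruent to $w$ modulo $b$.
\end{lemma}
\begin{proof}
The fiber of $D_v$ over $\fp$ is irreducible and dominates a component of the smooth locus of $F_{\kappa^\flat}$. By the fiberwise criterion, $t\colon D_v\to F$ is flat at the points of a dense open subset of this fiber. The $V$-points of $D_v$ have dense image in the fiber, because \'etale coordinates along the common section can be given arbitrary values in $\fm_V$. We can thus choose $\theta\in D_v(V)$ such that $t$ is flat at $\theta(\fp)$. Put $w=t(\theta)$.

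Fix $c\in\fm_V\smallsetminus\fp$. If no power of $c$ has the required property, choose for each $i$ a point $w_i\notin D(v)$ congruent to $w$ modulo $c^i$. These define a point $w^*\in F(V^*)$ over a non-principal ultrapower $V^*$ of $V$. The ideal $\fp^*=\bigcap_ic^iV^*$ is prime and lies over $\fp$, and $w^*\equiv w$ modulo $\fp^*$. By $(*)$, applied over the localization $V^*_{\fp^*}$, the point $w^*$ lifts to a point $\theta^*$ of $D_v$ congruent to $\theta$ modulo $\fp^*$. The maximal ideal of this localization is $\fp^*\subseteq V^*$, so the coordinates of $\theta^*$ lie in $V^*$. Then almost all $w_i$ lift to $D_v(V)$, a contradiction.
\end{proof}

Let $x\in X(\kappa)$ be the center of $w$. Let $\mathcal U$ be the henselization of $X_V$ at the closed point of $w$, with its flat projection $\mathrm{pr}\colon\mathcal U\to X_\kappa$. A \emph{symmetry} is a $V$-automorphism $h$ of $\mathcal U$ such that $(\mathrm{pr},\mathrm{pr}\circ h)$ factors through a correspondence over $\kappa$. Then $hw\in\Gamma w=\Gamma v$.

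\begin{lemma}\label{L:continuity}
There is an $n\geq2$ such that $hw\equiv w$ modulo $b$ in $F(V)$ for every symmetry $h$ that is the identity modulo $\fm_x^n$.
\end{lemma}
\begin{proof}
For an invariant lattice $N$ of rank $l$ on $X$, let $N(w)\subseteq K^l$ be the $V$-span of the values of its sections at $w$. We claim that, for $n$ large and independent of $h$,
\begin{equation}\label{E:close}
\mu(hw)-\mu(w)\in b\,N(w)\qquad\text{for all $\mu\in\Gamma(X,N)$.}
\end{equation}
First let $N\subseteq\sO_X^l$. By invariance, flatness and the Artin--Rees lemma,
\[
h^*\mu-\mu\in N\sO_{\mathcal U}\cap\fm_x^n\sO_{\mathcal U}^l\subseteq\fm_x^{n-c}N\sO_{\mathcal U}
\]
for a constant $c$. Since $V/\fp$ has rank one, $\fm_x^{n-c}V\subseteq bV$ for $n\gg0$. This proves~\eqref{E:close}. In general $\fj^eN\subseteq\sO_X^l$ for some $e$. Choose $a\in\fj^e$ such that $a(w)$ generates $\fj^e(w)$. The first case, applied to $a$ and $a\mu$, gives $a(hw)/a(w)\in1+bV$ and then~\eqref{E:close}.

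Now write $X'$ as the blow-up of $J$ and $J^e\sE_i=N_i\sO_{X'}$ as in Lemma~\ref{L:lattices}. Choose $a\in J$ such that $a(w)$ generates $J(w)$. Over the corresponding chart of $X'$, the scheme $P$ is open in an affine scheme whose ring is generated by $A$, the ratios $a'/a$ with $a'\in J$, and the entries of the vectors $g_i\mu/a^e$ with $\mu\in N_i$. Here $(g_i)$ is the coordinate in $G$, which is the same for $w$ and $hw$. It remains to apply~\eqref{E:close} to $\sO_X$, $J$ and the $N_i$.
\end{proof}

\begin{proposition}\label{P:finite}
If some presentation is tight at $v^\flat$, then $\Gamma v=T(v)$ for a single correspondence $T$.
\end{proposition}
\begin{proof}
Take $w$, $b$ and $n$ from the two lemmas, and $T^0$ from Proposition~\ref{P:jets} for $x$ and $n$. We show that $T=DT^0$ works.

A point of $\Gamma v=\Gamma w$ has the form $t(\theta)$ with $\theta\in T'_w(V)$, for some correspondence $T'$ over $\kappa$. At the closed point of $\theta$, the kernels of $ds$ and $dt$ have the same dimension $r$. So there is a map $u\colon T'\to\Aff^r$, defined near this point, such that both $(s,u)$ and $(t,u)$ are \'etale. The level set $u=u(\theta)$ defines a section $\sigma\colon\mathcal U\to T'_V$ of $s$ through $\theta$, and $t\sigma$ identifies $\mathcal U$ with a henselization of $X_V$.

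The restriction of $\sigma$ to $x_n\times\Spec V$ is a $V$-point of the reduced scheme $S_{T'}$, so it maps into $\overline E$. By Proposition~\ref{P:jets} and $(*)$, some $V$-point of $S_{T^0}$ has the same image. By smoothness, it extends to a section $\sigma_0\colon\mathcal U\to T^0_V$ of $s$. Then $t\sigma_0$ identifies $\mathcal U$ with the same henselization, and
\[
h=(t\sigma_0)^{-1}\circ t\sigma
\]
is the identity modulo $\fm_x^n$. The map $(\sigma,\sigma_0h)$ to $T'(T^0)^{-1}$ shows that $h$ is a symmetry. The two lemmas give $hw\in D(v)$, and hence $t(\theta)=t\sigma_0(hw)\in(DT^0)(v)$.
\end{proof}

\section{Existence of tight presentations}\label{S:tight}

We now carry out the induction step and prove Theorem~\ref{T:structure}.

\subsection{Contents}
Let $R\to R'$ be a flat homomorphism with $R$ local artinian, so that $R'$ is a free $R$-module. Let $E$ be a finite $R$-module. For $\omega\in E\otimes R'$ there is a smallest submodule $N\subseteq E$ with $\omega\in N\otimes R'$, the \emph{content} of $\omega$. It is generated by the coordinates of $\omega$ in a basis of $R'$, so it commutes with base change. This is the artinian case of the left adjoint that Rydh uses to descend subsheaves and subalgebras in \cite[Thm.~6.3]{Ryd16} and \cite[\S4]{Ryd23}.

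Let $\sE$ be a locally free invariant lattice on a model $X'$ and let $\iota$ be a section of $\sE$ over an open subset $U$. Let $\Sigma\subseteq X'\smallsetminus X^\circ$ be closed and invariant, and fix $\nu\geq1$. In this subsection all correspondences are over $k$ and are pulled back to $X'$. For a point $z$ of a scheme, put $A_z=\sO_z/\fm_z^\nu$. If $\tau$ is a generic point of $s^{-1}\Sigma=t^{-1}\Sigma$, then $s(\tau)$ and $t(\tau)$ are generic points of $\Sigma$, and each of their maximal ideals generates $\fm_\tau$.

For a generic point $\xi$ of $\Sigma$, let $N_\xi\subseteq\sE\otimes A_\xi$ be the sum of the contents of the elements
\[
t^*\iota\in t^*\sE\otimes A_\tau=s^*\sE\otimes A_\tau,
\]
taken over all $T$ and all such $\tau$ with $s(\tau)=\xi$ and $t(\tau)\in U$.

\begin{lemma}\label{L:content}
The kernel $M$ of $\sE\to\prod_\xi(\sE\otimes A_\xi)/N_\xi$ is an invariant lattice and $\iota\in\Gamma(U,M)$.
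\end{lemma}
\begin{proof}
The identity correspondence shows that $\iota$ is a section of $M$. Let $T$ be a correspondence. The associated points of $s^*(\sE/M)$ and $t^*(\sE/M)$ are generic points $\tau$ of $s^{-1}\Sigma$. By symmetry, it is thus enough to prove that $N_{\xi'}\otimes A_\tau\subseteq N_\xi\otimes A_\tau$, where $\xi=s(\tau)$ and $\xi'=t(\tau)$.

Let $(T',\tau')$ occur in the definition of $N_{\xi'}$ and put $C=A_\tau\otimes_{A_{\xi'}}A_{\tau'}$. Since contents commute with base change, we have to show that the pull-back of $\iota$ lies in $N_\xi\otimes C$. The minimal primes $\eta$ of $C$ are points of $TT'$ that occur in the definition of $N_\xi$, so this holds in every $C_\eta$. But $C$ is flat over $A_\xi$, with reduced noetherian closed fiber. By d\'evissage, $E\otimes C\to\prod_\eta E\otimes C_\eta$ is injective for every finite $A_\xi$-module $E$. Take $E=(\sE\otimes A_\xi)/N_\xi$.
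\end{proof}

\subsection{The induction step}

\begin{proposition}\label{P:step}
If some presentation is tight at $v^\flat$, then some presentation is tight at $v$.
\end{proposition}
\begin{proof}
We keep the notation of Section~\ref{S:orbits}, except that $x$ now denotes the center of $v$ on the $k$-scheme $X'$. We may assume that $x\notin X^\circ$.

\smallskip\noindent\emph{Step 1: a generic center.}
The centers on $X'$ of the points of $\Gamma v$ are exactly the points $t(\tau)$, where $\tau$ is a point of a correspondence over $k$ with $s(\tau)=x$. This follows from Hensel's lemma, since $\kappa$ has infinite transcendence degree over $k(x)$. The closure $\Sigma$ of this set is invariant and disjoint from $X^\circ$. By Proposition~\ref{P:finite}, the set is the image of one noetherian scheme, so it contains the generic points of $\Sigma$. After replacing $v$ by another point of its orbit, we may assume that $x$ is a generic point of $\Sigma$.

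Let $U\subseteq X'$ be an affine open neighborhood of $x$. Its preimages $P_U$ and $F_U$ are affine. Put $Q=\Gamma(F_U,\sO)$ and $Q^\flat=Q\otimes_VV^\flat$.

\smallskip\noindent\emph{Step 2: the norm of the orbit.}
Choose $T$ over $\kappa$ with $T(v)=\Gamma v$. Replace $T$ by $TD$, and then $T_v$ by the preimage of $F_U$. Let $\tau_1,\dots,\tau_m$ be the generic points of the closed fiber of $T_v$. Since $T_v$ is smooth over $V$, their local rings $O_i$ are valuation rings with the same value group as $V$. The generization of $\tau_i$ over $\fp$ is a generic point of the fiber of $T_v$ over $\fp$. Because of the factor $D$, it maps to a generic point $\eta_i$ of $F_{\kappa^\flat}$, and $F$ is smooth at $\eta_i$.

Let $|\cdot|$ be an absolute value on $\kappa^\flat$ with valuation ring $V/\fp$. The ring $O_i/\fp O_i$ defines a multiplicative seminorm $|\cdot|_i$ on $Q^\flat$ with values in $|\kappa^\flat|$. We have $|f|_i\leq1$ if and only if $t^*f\in O_i$, and $|f|_i=0$ if and only if $f(\eta_i)=0$.

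On a smooth scheme over $V/b$, with $b\in\fm_V\smallsetminus\fp$, a function that is zero in the local rings of the generic points is zero. So if $|f|_i\leq1$, then $t^*f$ is regular along the component $\overline{\{\tau_i\}}$. If $|f|_i=1$, then it is a unit at some $V$-point through that component. Hence
\[
\|f\|:=\max_i|f|_i=\max\bigl\{|f(w)| : w\in\Gamma v\cap F_U(V)\bigr\}.
\]
The same argument applies to any other correspondence $T'$ and gives:
\begin{equation}\label{E:bounded}
\|f\|\leq1\ \Longrightarrow\ \text{$t^*f$ is regular along the closed fiber of $T'_v\times_FF_U$.}
\end{equation}
Choose a minimal set of indices that still computes $\|\cdot\|$, and suppose that it contains $1$. Then there is an $h\in Q^\flat$ with $|h|_1=1$ and $|h|_i<1$ for the other indices $i$ in this set.

\smallskip\noindent\emph{Step 3: generators at $\tau_1$.}
The local ring $\sO_{F,\eta_1}$ is a valuation ring. Let $L$ be its fraction field, which is the function field of a component of $F_K$, and put $R=O_1\cap L$. Then $R\subseteq\sO_{F,\eta_1}$. The valuation ring $R$ has the same value group as $V$, so $R/\fm_VR$ is a field.

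We claim that $R$ is essentially of finite type over $V$. The map $T_v\to F_U$ is flat over a dense open subset of the reduced generic fiber. By Raynaud--Gruson~\cite[Thm.~5.2.2]{RG71}, its strict transform is flat after blowing up a finitely generated ideal on $F_U$ that is trivial on this subset. Being a valuation ring, $O_1$ is a local ring of the strict transform. It is faithfully flat over a local ring of the blow-up with fraction field $L$. That local ring must be $O_1\cap L$, which proves the claim.

Thus $R$ is a localization of $V[f_1/f_0,\dots,f_l/f_0]$ with $f_j\in Q^\flat$ and $f_0(\eta_1)\neq0$. We multiply all $f_j$ by a function that is non-zero at $\eta_1$ and vanishes on the other components of the generic fiber of $F_U$. We then multiply by a constant so that $|f_0|_1=1$, and finally by a high power of $h$. After this,
\[
\|f_j\|\leq1\ \text{ for all $j$},\qquad f_0\in R^\times.
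\]

\smallskip\noindent\emph{Step 4: an invariant lattice.}
Choose $b\in\fm_V\smallsetminus\fp$ with $bf_j\in Q$ for all $j$. The ring $Q$ is a quotient of $\Gamma(P_U,\sO)\otimes_kV$. Choose a finite-dimensional $G$-stable subspace $W\subseteq\Gamma(P_U,\sO)$ that generates this algebra, such that each $bf_j$ lifts to some $\lambda_j\in W\otimes V$.

Let $\sE$ be the sheaf on $X'$ of $G$-equivariant maps $P\to W^\vee$. Restriction to $X^\circ\times\{1\}$ makes it a locally free invariant lattice, of rank $n=\dim W$. The closed immersion $P_U\to W^\vee$ is a section $\iota\in\Gamma(U,\sE)$. The point $y$ identifies $v^*\sE$ with $W^\vee\otimes V$. On $T'_v\times_FF_U$ we then have $\lambda_j(t^*\iota)=b\,t^*f_j$, for every correspondence $T'$.

Choose $\nu$ with $\fm_x^\nu V\subseteq bV$, and let $M\subseteq\sE$ be the lattice of Lemma~\ref{L:content}. Each $\lambda_j$ induces an $A_x$-linear map $\sE\otimes A_x\to V/b$. Let $(T',\tau)$ occur in the definition of $N_x$. By~\eqref{E:bounded}, the image of $t^*\iota$ in $(V/b)\otimes_{A_x}A_\tau$ is zero. Since $A_\tau$ is flat over $A_x$, the content of $t^*\iota$ lies in the kernel of $\lambda_j$. So $N_x$ lies in this kernel.

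Let $\Lambda\subseteq W^\vee\otimes V$ be the image of $v^*M$, a free $V$-module of rank $n$. We have shown that each $\lambda_j/b$ is a $V$-valued linear form on $\Lambda$. Let $Y_v$ be the closure of the generic fiber of $F_U$ in the affine space over $V$ attached to $\Lambda$. Then the $f_j$ are regular functions on $Y_v$. Since $t^*\iota$ is a section of $t^*M=s^*M$, we have a morphism $T_v\to Y_v$.

At the image of $\tau_1$ the function $f_0$ is a unit. The local ring of $Y_v$ at this point is therefore a subring of $L$. It is dominated by $R$ and contains all $f_j/f_0$, so it equals $R$. The image of $\tau_1$ is thus a generic point of the closed fiber of $Y_v$, at which this fiber is reduced.

\smallskip\noindent\emph{Step 5: the new presentation.}
Pass to a model on which $M$ becomes locally free, and add $M$ to the list of lattices. The group becomes $G'=G\times\GL_n$. Let $Y_1\subseteq\PP^n$ be the closure of $\iota(U\cap X^\circ)\subseteq\Aff^n$. Choose an embedding of $G'$ on which $(g,g')\mapsto[g'Y_1]\in\Hilb(\PP^n)$ is a morphism. By Lemma~\ref{L:flatten}, there is a presentation $q'\colon P'\to Z'$ with $Z'$ dominating this embedding. Let $Y\subseteq Z'\times\Aff^n$ be the affine part of the universal family. It is flat over $Z'$ with fibers of pure dimension $d$.

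The map $q'$ and the coordinates of $\iota$ in the frame of $M$ define a $Z'$-morphism $e\colon P'_U\to Y$. It is an open immersion on $(U\cap X^\circ)\times G'$. Choose a lift $y'\in P'(V)$ of $v$. It identifies $\Lambda$ with $V^n$. It also identifies $Y_v$ with $Y\times_{Z'}\Spec V$, since both are flat over $V$ and they have the same generic fiber. By Step~4 and Lemma~\ref{L:criterion}, the closed point of $y'$ is tight.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:structure}]
The presentation with $X'=X$, $G=1$ and $Z=\Spec k$ is tight at every valuation of rank zero. By Proposition~\ref{P:step} and induction on the rank, every valuation admits a presentation that is tight at it.

Consider the Riemann--Zariski space of all valuation rings of the function fields of the components of $X$ that have a center on $X$. It is quasi-compact. Each of its points has finite rank and extends to a valuation in our sense: take a Gauss extension in uncountably many variables, followed by an algebraic closure. The tight loci of the presentations therefore pull back to an open cover of this space. Take a finite subcover and a common refinement of the corresponding presentations. By Corollary~\ref{C:refine} it is tight everywhere, so $X'\to[Z/G]$ is smooth.

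For a general variety $X$, apply this to a smooth cover of $X^\nu$ that is affine and of pure dimension. The model and the lattices descend to $X^\nu$ by Lemma~\ref{L:descent}. The map $q$ descends since $qs=qt$.
\end{proof}

\section{Embeddings of solvable groups}\label{S:solvable}

In this section $B$ denotes a product of groups of invertible upper triangular matrices. We first reduce to embeddings of $B$.

\begin{proposition}\label{P:transfer}
Let $\mathcal P$ be a property of varieties that is local for the smooth topology. Suppose that, for every $B$, every embedding of $B$ is dominated by an embedding with $\mathcal P$. Then every variety $X$ has an invariant lattice $J_X$ of rank one whose blow-up has $\mathcal P$. These can be chosen such that $J_Y=f^*J_X$ for every smooth surjection $f\colon Y\to X$.
\end{proposition}
\begin{proof}
Let $q\colon P\to Z$ be the smooth map constructed in the proof of Theorem~\ref{T:structure}, and let $B\subseteq G$ be the upper triangular subgroup. Choose an embedding $Z_B$ of $B$ with $\mathcal P$ that dominates the closure of $B$ in $Z$. Then $Z'=G\times^BZ_B$ is an embedding of $G$ that dominates $Z$ and has $\mathcal P$. The scheme $P\times_ZZ'$ is smooth over $Z'$. It thus has $\mathcal P$, and it is the closure of the graph of $X^\circ\times G\to Z'$. By the argument of Lemma~\ref{L:flatten}~(i), it is a $G$-torsor over a model of $X$, and this model has $\mathcal P$.

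Call two varieties equivalent if each is covered by the other. Choose one variety in every equivalence class, together with a lattice as above, and transport the lattice to the whole class by Lemma~\ref{L:descent}.
\end{proof}

Fibering in curves goes back to de Jong~\cite{dJ96} and was used for Macaulayfication in~\cite[\S4.1]{Hon04}. The following form of the curve step involves no choices.

Let $\pi\colon C\to S$ be flat and projective with fibers of pure dimension one, and put $H=\sH^0(\pi^!\sO_S)$. This is the top cohomology sheaf of the relative dualizing complex, so it commutes with arbitrary base change. Its support is the set of points where the fibers are not Cohen--Macaulay, and is finite over $S$.

\begin{lemma}\label{L:curves}
Suppose that $S$ is a Cohen--Macaulay variety and that the zeroth Fitting ideal of $\pi_*H$ is invertible. Let $i$ be the inclusion into $C$ of the complement of the support of $H$. Then $\Spec_Ci_*i^*\sO_C$ is finite over $C$ and Cohen--Macaulay.
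\end{lemma}
\begin{proof}
By Cramer's rule, $\pi_*H$ locally has a presentation by a square matrix with regular determinant. It thus has Tor-dimension at most one, and it is supported on a divisor. We may work \'etale-locally on $S$ and choose a finite $S$-morphism $\rho\colon C\to\PP^1_S$. The sheaf $N=\rho_*\sO_C$ is flat over $S$, so it locally has a free resolution $0\to L_1\to L_0\to N\to0$. By duality, we locally have an exact sequence
\[
0\to N^\vee\to L_0^\vee\to L_1^\vee\to\rho_*H\to0.
\]
Since $\rho_*H$ has Tor-dimension at most one over $S$, it has Tor-dimension at most two over $\PP^1_S$. Hence $N^\vee$ and $N^{\vee\vee}$ are locally free.

The support of $\rho_*H$ has codimension at least two in the Cohen--Macaulay scheme $\PP^1_S$, and $N$ is locally free on its complement. The direct image of $N$ from this complement is therefore $N^{\vee\vee}$. It equals $\rho_*i_*i^*\sO_C$, because $C$ is Cohen--Macaulay outside the support of $H$ and the additional points removed have codimension at least two. So $\Spec_Ci_*i^*\sO_C$ is finite and flat over $\PP^1_S$.
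\end{proof}

\begin{proposition}\label{P:solvable}
Every embedding of $B$ is dominated by a Cohen--Macaulay embedding.
\end{proposition}
\begin{proof}
Choose a chain $B=N_0\supset N_1\supset\dots\supset N_r=1$ of smooth connected normal subgroups of $B$ with one-dimensional quotients. We prove the statement for $B$-equivariant embeddings of $B/N_i$, by induction on $i$. The case $i=0$ is trivial.

Let $E$ be an embedding of $B/N_{i+1}$ and let $C_1\subseteq E$ be the closure of $N_i/N_{i+1}$, an integral curve. Choose an embedding $S$ of $B/N_i$ on which $gN_i\mapsto[gC_1]\in\Hilb(E)$ is a morphism. The universal family $C\to S$ is an embedding of $B/N_{i+1}$ that dominates $E$. The Fitting ideal of $\pi_*H$ is $B$-stable and is trivial on the open orbit. We blow it up and use the induction hypothesis to dominate the result by a Cohen--Macaulay embedding. After this base change, Lemma~\ref{L:curves} gives a Cohen--Macaulay $B$-variety that is finite over $C$ and isomorphic to $C$ over the open orbit. It is the required embedding.
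\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
Being Cohen--Macaulay is local for the smooth topology. By Proposition~\ref{P:solvable}, we may apply Proposition~\ref{P:transfer} to this property. Let $\widetilde X$ be the blow-up of $J_X$. It is an isomorphism over $X^\circ$, and (ii) holds because blow-ups commute with flat base change.
\end{proof}

\section{Applications}\label{S:applications}

De Jong's theorem has an equivariant version for finite groups~\cite[Thm.~7.3]{dJ96}. We now show that a version for connected groups is exactly as hard as functorial resolution.

\begin{theorem}\label{T:resolution}
Let $k$ be algebraically closed. The following are equivalent.
\begin{enumerate}
\item Every integral projective variety with an action of a smooth connected solvable linear group admits an equivariant alteration by a smooth integral projective variety.
\item For every $B$, every embedding of $B$ is dominated by a smooth embedding.
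\item One can attach to every variety $X$ a projective birational morphism $R(X)\to X$, with $R(X)$ smooth, that is an isomorphism over $X^\circ$ and commutes with all smooth morphisms.
\end{enumerate}
\end{theorem}
\begin{proof}
(iii)$\Rightarrow$(i). The action lifts to $R(X)$ as in Corollary~\ref{C:stacks}.

(i)$\Rightarrow$(ii). Let $Z'\to Z$ be a smooth equivariant alteration of an embedding of $B$. The preimage of the open orbit is the product of $B$ with the fiber over $1$. This fiber is finite and integral, so it is $\Spec k$ and $Z'\to Z$ is an isomorphism over $B$. A power of an ample line bundle on $Z'$ can be linearized~\cite[Cor.~1.6]{MFK94}, so $Z'$ is an embedding.

(ii)$\Rightarrow$(iii). By Proposition~\ref{P:transfer}, every variety has a smooth model. Consider classes $\mathcal C$ of varieties that contain $\Spec k$, are closed under finite disjoint unions, and contain every variety covered by a member. A \emph{polarized resolution} on $\mathcal C$ assigns to each $Y\in\mathcal C$ a resolution $R(Y)\to Y$ that is an isomorphism over $Y^\circ$, and a relatively ample $\mathbb Q$-divisor $H_Y$ supported over $Y\smallsetminus Y^\circ$, both compatible with all smooth morphisms. The class of smooth varieties has one. By Zorn's lemma, there is a maximal class with a polarized resolution. Let $X$ be any variety. We show that it belongs to this class.

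Let $U\subseteq X$ be the largest open subset that lies in $\mathcal C$. It is invariant. For $e$ large and divisible, the direct image $J_U$ of $\sO(eH_U)$ is an invariant lattice on $U$ that generates $\sO(eH_U)$ and has blow-up $R(U)$. For $l\gg0$, the sections of $(\sO_X:\fj^l)$ whose restrictions to $U$ lie in $J_U$ form an invariant lattice $J$ on $X$ that extends $J_U$.

Let $X'$ be the blow-up of $J$. Regard $X'$ as a variety in its own right, and let $X''\to X'$ be a smooth model of it, given by a lattice $J'$. Since $X'|_U=R(U)$ is smooth, $J'$ is trivial over $U$. Write $J\sO_{X''}=\sO(H)$ and $J'\sO_{X''}=\sO(H')$. For small rational $\varepsilon>0$, the divisor $(H+\varepsilon H')/e$ is ample over $X$. It is invariant and restricts to $H_U$. By Lemma~\ref{L:descent}, we obtain a polarized resolution on the varieties covered by $X$.

Finally, let $Y$ be covered by the disjoint union of $X$ and a member of $\mathcal C$. Then $Y=Y_1\cup Y_2$ with open subsets $Y_1$ covered by $X$ and $Y_2\in\mathcal C$. The intersection $Y_1\cap Y_2$ is covered by $U$, so the two polarized resolutions agree there and glue. This extends the polarized resolution to a class containing $X$ and $\mathcal C$. By maximality, $X\in\mathcal C$.
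\end{proof}

\begin{thebibliography}{MFK94}

\bibitem[AS09]{AS09}
I.~Androulidakis and G.~Skandalis, \emph{The holonomy groupoid of a singular foliation}, J. Reine Angew. Math. \textbf{626} (2009), 1--37.

\bibitem[Art69]{Art69}
M.~Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES \textbf{36} (1969), 23--58.

\bibitem[\v{C}es21]{Ces21}
K.~\v{C}esnavi\v{c}ius, \emph{Macaulayfication of Noetherian schemes}, Duke Math. J. \textbf{170} (2021), 1419--1455.

\bibitem[CH21]{CH21}
C.~Chiu and H.~Hauser, \emph{Isosingular loci of algebraic varieties}, arXiv:2107.12961.

\bibitem[dJ96]{dJ96}
A.~J. de~Jong, \emph{Smoothness, semi-stability and alterations}, Publ. Math. IH\'ES \textbf{83} (1996), 51--93.

\bibitem[EGA]{EGA}
A.~Grothendieck, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique IV, troisi\`eme partie}, Publ. Math. IH\'ES \textbf{28} (1966).

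\bibitem[Fal78]{Fal78}
G.~Faltings, \emph{\"Uber Macaulayfizierung}, Math. Ann. \textbf{238} (1978), 175--192.

\bibitem[H{\o}n04]{Hon04}
M.~H{\o}nsen, \emph{A compact moduli space for Cohen--Macaulay curves in projective space}, Ph.D. thesis, MIT, 2004.

\bibitem[Kaw00]{Kaw00}
T.~Kawasaki, \emph{On Macaulayfication of Noetherian schemes}, Trans. Amer. Math. Soc. \textbf{352} (2000), 2517--2552.

\bibitem[Lou23]{Lou23}
R.~Louis, \emph{A series of Nash resolutions of a singular foliation}, arXiv:2301.08706.

\bibitem[Mac26]{Mac26}
E.~MacBrough, \emph{Normal Macaulayfication}, arXiv:2611.35647.

\bibitem[Miy25]{Miy25}
T.~Miyamoto, \emph{Finiteness of leaps of modules of integrable derivations of algebras of finite type}, arXiv:2512.00690.

\bibitem[Moh21]{Moh21}
O.~Mohsen, \emph{Blow-up groupoid of singular foliations}, arXiv:2105.05201.

\bibitem[MFK94]{MFK94}
D.~Mumford, J.~Fogarty and F.~Kirwan, \emph{Geometric invariant theory}, third ed., Springer, 1994.

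\bibitem[RG71]{RG71}
M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem[Ryd16]{Ryd16}
D.~Rydh, \emph{Approximation of sheaves on algebraic stacks}, Int. Math. Res. Not. IMRN (2016), no.~3, 717--737.

\bibitem[Ryd23]{Ryd23}
D.~Rydh, \emph{Absolute noetherian approximation of algebraic stacks}, preprint, 2023.

\bibitem[Stacks]{Stacks}
The Stacks Project Authors, \emph{The Stacks project}, \url{https://stacks.math.columbia.edu}.

\bibitem[Tia26]{Tia26}
C.~Tian, \emph{Resolution of singularities in positive characteristic: Frobenius--Hasse towers and exceptional-history descent}, arXiv:2608.20066.

\bibitem[W{\l}o05]{Wlo05}
J.~W{\l}odarczyk, \emph{Simple Hironaka resolution in characteristic zero}, J. Amer. Math. Soc. \textbf{18} (2005), 779--822.

\end{thebibliography}

\end{document}
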